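# On Hamiltonians for $p$-adic Toda chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We diagonalize the closed quantum Toda chain over a $p$-adic field, for any number $n$ of particles, any $p$, and any coupling constant of absolute value less than one. Its Baxter operators are compact. They have an orthogonal eigenbasis indexed by the generic representations of $\mathrm{GL}(n)$ that solve Bethe equations written in Rankin–Selberg $\gamma$-factors, and each eigenvalue is a sum of two $\gamma$-factors. The proof rests on an exact factorization of Bessel functions, uniform in the ramification. This turns the chain into a lattice model with one species of particle for each inertial class of supercuspidal representations.

## 1. Overview

Brubaker and Schultz [BS] realized a row of the six-vertex model for spherical Whittaker functions of $p$-adic $\mathrm{GL}(n)$ as a discrete time evolution. They were guided by the theorem of Kazhdan and Kostant that real Whittaker functions diagonalize the quantum Toda chain, and they hoped for a Hamiltonian description of natural operators in $p$-adic representation theory.

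Over $\mathbb R$, the Toda Hamiltonians may be traded for Baxter's integral operators, found by Pasquier and Gaudin [PG] for the closed chain and by Gerasimov, Lebedev and Oblezin [GLO] for the open chain. Their kernels make sense over any local field. We solve the resulting $p$-adic spectral problems, including all wildly ramified eigenfunctions. Theorem 1 treats the open chain. Our main result, Theorem 2, treats the closed chain with coupling $|\Lambda|<1$. Its eigenvalues are
$$\gamma(1,\pi^\vee\times\chi,\psi)+\xi\,\chi(\Lambda)^{-1}\gamma(1,\pi\times\chi^{-1},\psi),$$
where $\chi$ is the spectral parameter and $\xi$ is the twist in the boundary condition. The representations $\pi$ that occur are exactly those for which the poles cancel, both in this expression and in its analogues with $\chi$ replaced by a supercuspidal representation. For the real closed chain, Bethe equations written in $\Gamma$-functions need an infinite series of corrections [NS, KT]. Over a $p$-adic field they are exact.

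The closed chain is also a basic example in the analytic Langlands correspondence, attached to $\mathbb P^1$ with two irregular points (see [BRT] for the archimedean case). Braverman and Kazhdan [BK1] ask for a description of non-archimedean Hecke spectra by Galois data. Eigenvalues for $\mathrm{PGL}(2)$ with four marked points were studied in [Kon, EFK], and [BK2] attaches Hecke eigenvalues on framed bundles over $\mathbb P^1$ to square-integrable representations. Through the local Langlands correspondence, Theorem 2 describes the entire Toda spectrum by representations of the Weil group. We know of no earlier complete solution of such a problem in arbitrary rank. We work directly with the integral kernel and do not use the moduli interpretation.

Several ingredients have precedents. The open kernel occurs in Jacquet's formula for Fourier transforms of Kloosterman integrals [J], and Theorem 1(a) is a spectral counterpart of that formula. Our recursion for eigenfunctions imitates the Mellin–Barnes recursion of [KL]. Shuffle products with Rankin–Selberg kernels appear in Kapranov's work on Hall algebras [Ka], and slope factorizations of shuffle algebras in Neguţ's [N]. The unramified part of Theorem 2 is a $q$-boson model, for which see [Ts, vD, Kor]. The main new steps are the exact factorization in Theorem 1(b,c) and the passage from long open chains to the closed chain in Section 6.

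## 2. Preliminaries and statement of results

### 2.1. Gamma factors

Let $F$ be a finite extension of $\mathbb Q_p$, with integers $\mathfrak o$, maximal ideal $\mathfrak p$ and residue cardinality $q$. Fix an additive character $\psi$ trivial on $\mathfrak p$ but not on $\mathfrak o$. Let $da$ be self-dual and $d^\times a=da/|a|$.

A point of the Bernstein variety of $\mathrm{GL}_n(F)$ is a formal sum $\pi$ of supercuspidal representations of total rank $|\pi|=n$. We identify it with the irreducible generic representation having this support, and write $\omega_\pi$ for its central character. Put
$$\Gamma(\pi/\tau)=\gamma(1,\pi^\vee\times\tau,\psi),$$
with $\gamma$ as in [JPSS]. This is multiplicative in both arguments. For characters, $\Gamma(\chi/1)=\int\psi(a)\chi(a)\,d^\times a$.

Write $\rho_z=\rho\otimes z^{\operatorname{val}\det}$. In each inertial class of supercuspidals choose a unitary member $\rho$, called a *species*. Let $o_\rho$ be the number of $z$ with $\rho_z\simeq\rho$, and let $t_\rho=q^{o_\rho}$. A component $\Omega$ of the Bernstein variety is specified by its *content*, a multiset of species. Its regular functions are the Laurent polynomials in variables $\zeta_j=z_j^{o_{\rho_j}}$ that are symmetric within each species. For species $\rho,\rho'$, the definition of $\gamma$ by $L$- and $\varepsilon$-factors gives
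$$\Gamma(\rho_z/\rho'_w)=\kappa(\rho,\rho')\,(z/w)^{-c(\rho,\rho')}\left(\frac{1-t_\rho (z/w)^{o_\rho}}{1-(z/w)^{o_\rho}}\right)^{\delta_{\rho,\rho'}}.\tag{1}$$
Here $\kappa\neq0$, and $c(\rho,\rho')=c(\rho',\rho)\ge0$ is the Swan conductor of the tensor product of the parameters of $\rho^\vee$ and $\rho'$. Extend $c$ biadditively, $\kappa$ bimultiplicatively and $\omega$ multiplicatively to differences of contents. For tempered $\pi,\tau$ we have
$$\overline{\Gamma(\pi/\tau)}=\omega_\pi(-1)^{|\tau|}\omega_\tau(-1)^{|\pi|}\,\Gamma(\tau/\pi),\qquad \omega_\rho(-1)^{|\rho|-1}\kappa(\rho,\rho)<0.\tag{2}$$
The inequality follows from $\varepsilon(\frac12,\rho^\vee\times\rho,\psi)=\omega_\rho(-1)^{|\rho|-1}$ [BH1]. The quotient $c(\rho,\rho')/|\rho||\rho'|$ satisfies the ultrametric inequality [BH2, §3.1]. Hence, for all contents $A,A',B$,
$$|B|\,c(A,A')\le |A|\,c(B,A')+|A'|\,c(A,B).\tag{3}$$

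### 2.2. States and the shuffle algebra

Let $\mathcal A_n=\bigoplus_{|\Omega|=n}\mathbb C[\Omega]$ and $\mathcal A=\bigoplus_n\mathcal A_n$. *Degree* means total degree in the $z_j$. Besides the pointwise product, $\mathcal A$ has the associative product
$$(a*b)(\pi)=\sum_{\pi=\pi'+\pi''}\Gamma(\pi'/\pi'')\,a(\pi')\,b(\pi''),$$
in which the simple poles along diagonals cancel by symmetry.

A *state* $\lambda$ is a finite multiset of *particles* $j$, each with a species $\rho_j$, a rank $|j|=|\rho_j|$ and a position $\lambda_j\in o_{\rho_j}\mathbb Z$. We use the same letter for a set of particles and its content, so $|I|$ always means total rank. Let $P_\lambda\in\mathcal A$ be the product over species of the Hall–Littlewood Laurent polynomials [M, Ch. III] in the $\zeta_j$, with parameter $t_\rho$ and parts $\lambda_j/o_\rho$. These form a basis of $\mathcal A$. Put $(t)_m=(1-t)\cdots(1-t^m)$, and let $v_\lambda$ be the product of $(t_\rho)_m/(1-t_\rho)^m$ over the groups of identical particles, $m$ being the size of the group.

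The Plancherel measures $\mu_n$ can be scaled so that the $P_\lambda$ form an orthogonal basis of $L^2(\mu_n)$ with
$$\|P_\lambda\|^2=v_\lambda^{-1}\prod_j d_{\rho_j}\prod_{i<j}|\kappa(\rho_i,\rho_j)|^{-2},\tag{4}$$
for constants $d_\rho>0$. Indeed, types identify the Plancherel measure of a component with that of a product of affine Hecke algebras of type A with parameters $t_\rho$ [BHK]. Macdonald's formula for their antispherical subalgebras [HO] gives (4) up to a constant on each component. This constant is read off from the top-dimensional part of the measure, whose density on the torus, before division by the permutation group, is $\prod_j d_{\rho_j}\prod_{i<j}|\Gamma(\rho_{i,z_i}/\rho_{j,z_j})|^{-2}$ [AP; BP, §2.13]. We fix the remaining scaling by taking $\mu_1$ dual to $d^\times a$.

The *polygon* of $\lambda$ is the lower convex hull of the points $(|I|,H_\lambda(I))$ for $I\subseteq\lambda$, where
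$$H_\lambda(I)=\sum_{j\in I}\lambda_j+c(I,\lambda\smallsetminus I).$$
The *polygon* of $x\in X_n=(F^\times)^n$ is the lower convex hull of the points $(k,\operatorname{val}(x_1\cdots x_k))$ for $0\le k\le n$, and its *degree* is $\operatorname{val}(x_1\cdots x_n)$. The *slopes* of $\lambda$ or $x$ are those of its polygon. Throughout, $s$ denotes an irrational number.

### 2.3. The Toda chains

For a character $\chi$ of $F^\times$, the open Baxter operator is
$$(Q^\circ_\chi f)(y)=\int_{X_n} f(x)\prod_{i=1}^n\psi(y_i/x_i)\chi(x_i/y_i)\prod_{i=1}^{n-1}\psi(x_{i+1}/y_i)\,d^\times x.$$

**Theorem 1.** *There are degree-preserving unitary isomorphisms $f\mapsto\hat f$ from $L^2(X_n)$ to $L^2(\mu_n)$, taking $C_c^\infty(X_n)$ into $\mathcal A_n$ and $f(a^{-1}\,\cdot)$ to $\omega_\pi(a)\hat f$ for $a\in F^\times$, with the following properties.*

(a) *The transform of $Q^\circ_\chi f$ is $\Gamma(\pi/\chi)\hat f$, with $\Gamma$ expanded in increasing degree.*

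(b) *Functions supported on the points with a given polygon correspond to the closed span of the $P_\lambda$ with that polygon.*

(c) *If $f'$ is supported on points with all slopes $<s$, and $f''$ on points with all slopes $>s$, then $\widehat{f'\otimes f''}=\hat f'*\hat f''$.*

We call the distribution $j_\pi:f\mapsto\hat f(\pi)$ the *Bessel function* of $\pi$. Section 5 defines it by an explicit recursion.

Now fix $\Lambda\in F^\times$ with $L=\operatorname{val}\Lambda\ge1$, and $\xi\in\mathbb C$ with $|\xi|=1$. Extend each $x\in X_n$ to a sequence by $x_{i+n}=\Lambda x_i$, and let $(Cx)_i=x_{i+1}$. Let $\mathcal H$ be the Hilbert space of functions with $\Psi(Cx)=\xi\Psi(x)$ that are square integrable modulo $C$. For unitary $\chi$, the closed Baxter operator is
$$(Q_\chi\Psi)(x)=\int_{X_n}K(x,y)\Psi(y)\,d^\times y,\qquad K(x,y)=\prod_{i=1}^n\psi\Big(\frac{y_i}{x_i}+\frac{x_{i+1}}{y_i}\Big)\chi\Big(\frac{x_i}{y_i}\Big).\tag{5}$$

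Let $D\subset X_n$ be the open and closed set of points with all slopes in $(s,s+L)$. It is a fundamental domain for $C$: the two-sided partial sums of $\operatorname{val}x_i-s$ have a unique minimum, and $x\in D$ exactly when it occurs at index $0$. Initially $\Psi$ in (5) is locally constant with compact support modulo $C$, and the integral is a sum of distributions indexed by the translates $C^kD$. We shall see that against any test function this sum is finite.

For supercuspidal $\rho$ of any rank, define
$$T(\pi,\rho)=\Gamma(\pi/\rho)+\xi^{|\rho|}\omega_\rho(\Lambda)^{-1}\Gamma(\rho/\pi).\tag{6}$$
Call $\pi$ a *Bethe representation* if $T(\pi,\rho)$ has no poles as a function of $\rho$. When $\pi=\pi_1+\dots+\pi_r$ has distinct supercuspidal constituents, this means
$$\omega_{\pi_j}(\Lambda)\prod_{i\ne j}\frac{\Gamma(\pi_i/\pi_j)}{\Gamma(\pi_j/\pi_i)}=\xi^{|\pi_j|}\qquad(1\le j\le r),$$
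with denominators cleared. By Theorem 1(b), the restriction of $j_\pi$ to $D$ is square integrable. Let $\Psi_\pi\in\mathcal H$ be its extension.

**Theorem 2.** *Let $n\geq1$ and $|\Lambda|<1$.*

(a) *As $\pi$ runs over the Bethe representations of $\mathrm{GL}_n(F)$, the functions $\Psi_\pi$ form an orthogonal basis of $\mathcal H$. The number of Bethe representations in a component $\Omega$ is the number of states of content $\Omega$ with all slopes in $(s,s+L)$.*

(b) *For every unitary $\chi$, the operator $Q_\chi$ extends to a compact operator on $\mathcal H$, and*
$$Q_\chi\Psi_\pi=T(\pi,\chi)\,\Psi_\pi .$$

For example, a supercuspidal $\pi$ occurs exactly when $\omega_\pi(\Lambda)=\xi^n$. The condition on $\Lambda$ cannot be dropped. For $n=1$ and $|\Lambda|=1$, the eigenvalues include Kloosterman sums over the residue field, and (6) fails.

## 3. Polygons and ordered products

Let $\mathcal A_{<s}$ and $\mathcal A_{>s}$ be the spans of the $P_\lambda$ with all slopes $<s$, respectively $>s$. Both contain $\mathcal A_0=\mathbb C$. The *reflection* $a^\vee(\pi)=a(\pi^\vee)$ is an isometry that reverses $*$ and negates slopes.

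**Lemma 3.** *The spaces $\mathcal A_{<s}$ and $\mathcal A_{>s}$ are closed under $*$. Multiplication $\mathcal A_{<s}\otimes\mathcal A_{>s}\to\mathcal A$ is an isometric isomorphism. It takes $P_\alpha\otimes P_\beta$ to a multiple of one $P_\lambda$, whose polygon is the concatenation of those of $\alpha$ and $\beta$.*

*Proof.* Given $\alpha,\beta$, let $\lambda$ be their union, with positions $\alpha_j-c(j,\beta)$ and $\beta_j+c(j,\alpha)$. Suppose that within each species the positions coming from $\alpha$ are smaller than those coming from $\beta$. Then (1) and the symmetrization formula for Hall–Littlewood polynomials give
$$P_\alpha*P_\beta=\kappa(\alpha,\beta)P_\lambda .\tag{7}$$
By (4), this has norm $\|P_\alpha\|\|P_\beta\|$.

Since $c\ge0$, we have $H_\lambda(I)+H_\lambda(J)\ge H_\lambda(I\cap J)+H_\lambda(I\cup J)$. Thus the minimizers of $H_\lambda(I)-s|I|$ are closed under union and intersection. They have equal ranks because $s$ is irrational, so there is just one. For $\lambda$ built from $\alpha,\beta$ as above, the same inequality gives
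$$H_\lambda(J)\ge H_\alpha(J\cap\alpha)+H_\beta(J\cap\beta),$$
with equality if $J\subseteq\alpha$ or $J\supseteq\alpha$. Hence $\alpha$ is the minimizer exactly when $\alpha$ has slopes $<s$ and $\beta$ has slopes $>s$, and then the polygons concatenate. In that case exchanging two particles of the same species between $\alpha$ and $\beta$ increases $H_\lambda$, so (7) applies. This proves the last two assertions.

The polynomial $P_\lambda$ is the symmetrized monomial of $\lambda$ plus monomials in the convex hull of its orbit. So $a\in\mathcal A_{>s}$ if and only if $\operatorname{ord}_I a+c(I,I^c)>s|I|$ for every nonempty $I$, where $\operatorname{ord}_I$ is the order of vanishing when the variables in $I$ are scaled to zero. In a term of $a*b$, write $I=I'\sqcup I''$ with $I'\subseteq\pi'$ and $I''\subseteq\pi''$. Then
$$\operatorname{ord}_I\Gamma(\pi'/\pi'')+c(I,I^c)=c(I',\pi'-I')+c(I'',\pi''-I'')+2c(\pi'-I',I'').$$
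Thus the inequalities pass from $a$ and $b$ to $a*b$. Reflection gives the claim for $\mathcal A_{<s}$. ∎

The symmetrization formula also shows that every $P_\lambda$ is a multiple of a product of one-particle states. These therefore generate $(\mathcal A,*)$.

**Example.** A state with two particles of rank one has a straight polygon exactly when $|\lambda_1-\lambda_2|\le2c(\rho_1,\rho_2)$. A one-particle state always has a straight polygon. For $n=2$, Theorem 1(b) says that these states account for the region $|x_2/x_1|\ge1$.

## 4. A connection to ice models

Take $\pi$ unramified with Satake parameters $z_1,\dots,z_n$, and $\chi=u^{-\operatorname{val}}$. Let $E(u)=\prod_j(1-uz_j)$, the reciprocal of the standard $L$-factor. By (1),
$$\Gamma(\pi/\chi)=(-q^{-1/2})^n\,E(qu)/E(u).$$
Up to the constant, this is the factor produced in [BS] by moving $e^{\phi_+(u;t)}$ past $\psi^*(z_1)\cdots\psi^*(z_n)$, at $t=-q$. Multiplication by it is a free-fermionic six-vertex row in the Schur basis, and a $q$-boson row in the Hall–Littlewood basis. Theorem 1(a) therefore identifies that Hamiltonian with the unramified part of the open Baxter operator.

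Equation (6) becomes Baxter's relation
$$(-q^{1/2})^n\,T\cdot E(u)=E(qu)+\xi q^nu^LE(u/q).$$
By Theorem 2 there are exactly $\binom{n+L-1}{n}$ polynomials $E$ of degree $n$ with $E(0)=1$ for which $T$ is a polynomial. For $n=2$ and $L=\xi=1$, the solution is $E=1-(q+1)u+u^2$ and $T=(1+u)/q$. In particular, Bethe representations need not be tempered.

## 5. Proof of Theorem 1

For $a\in\mathcal A_m$, $y\in F^\times$, and $\pi$ of any rank, set
$$(V_ya)(\pi)=\int\Gamma(\tau/\pi)\,a(\tau)\,\frac{\omega_\pi(y)}{\omega_\tau(y)}\,\omega_\tau(-1)^{m-1}\,d\mu_m(\tau).\tag{8}$$
We expand $\Gamma$ in increasing degree in $\tau$. Only finitely many terms contribute, since $\mu_m$ is invariant under unitary unramified twists. By (2), the operators $V_y$ from rank $n-1$ to rank $n$ and from rank $n$ to rank $n-1$ are adjoint. Also by (2),
$$r_\rho=\omega_\rho(-1)^{|\rho|-1}d_\rho\,\kappa(\rho,\rho)(1-t_\rho)>0.$$
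Put $r(\lambda)=\prod_jr_{\rho_j}$. For the trivial character, $\kappa=-q^{-1/2}$ and $d^{-1}=\operatorname{vol}(\mathfrak o^\times)=q^{-1/2}(q-1)$, so $r=1$.

**Lemma 4.** *Fix $\lambda$, $y$ and a component $\Omega$, and put $\theta_j=|j|\operatorname{val}y+c(j,\Omega)$. Call $j\in\lambda$ free if $\lambda_j<\theta_j$. Then $V_yP_\lambda$ vanishes on $\Omega$ unless $\lambda_j\le\theta_j$ for all $j$ and the content of the free particles is contained in $\Omega$. In that case*
$$V_yP_\lambda\big|_\Omega=r(\lambda)\,\kappa(\lambda,\Omega-\lambda)\,\omega_{\Omega-\lambda}(y)\prod_\rho(t_\rho)_{m_\rho}^{-1}\cdot P_{\lambda'},\tag{9}$$
*where $m_\rho$ counts the particles of species $\rho$ that are not free. The state $\lambda'$ has content $\Omega$. It contains each free particle $j$ at position $\lambda_j+c(j,\lambda-\Omega)$, and each of its other particles $i$ has position $|i|\operatorname{val}y+c(i,\lambda)$.*

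*Proof.* Let $w_i$ be the variables of $\pi$, and $\eta_i=w_i^{o_{\rho_i}}$. By (1), $\Gamma(\tau/\pi)\omega_\pi(y)/\omega_\tau(y)$ is
$$\kappa(\lambda,\Omega)\,\omega_{\Omega-\lambda}(y)\prod_jz_j^{-\theta_j}\prod_iw_i^{|i|\operatorname{val}y+c(i,\lambda)}$$
times, for each species, the Cauchy kernel [M, III.4]
$$\prod_{i,j}\frac{1-t\zeta_j/\eta_i}{1-\zeta_j/\eta_i}=\sum_\nu b_\nu(t)P_\nu(\zeta)P_\nu(\eta^{-1}).$$
Here $b_\nu$ is the product of $(t)_e$ over the multiplicities $e$ of the nonzero parts of $\nu$. Orthogonality selects the partition with parts $(\theta_j-\lambda_j)/o_\rho$, which gives the vanishing condition and $\lambda'$. By (2) and (4), $\omega_\lambda(-1)^{|\lambda|-1}\|P_\lambda\|^2$ equals $r(\lambda)\kappa(\lambda,\lambda)^{-1}$ divided by the product of $(t_\rho)_e$ over all groups of $e$ identical particles. The factors $b_\nu$ cancel the free groups. ∎

For two fixed components, $\lambda\mapsto\lambda'$ is injective and the ratios of norms in (9) take finitely many values. So $V_y$ is bounded between any two components. The following input from Rankin–Selberg theory is proved in the appendix.

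**Proposition 5.** (i) *For some $c_n>0$, the map $a\otimes\varphi\mapsto c_n\int\varphi(y)V_ya\,d^\times y$ extends to a unitary isomorphism $\mathcal V:L^2(\mu_{n-1})\otimes L^2(F^\times)\to L^2(\mu_n)$.*

(ii) *Let $x$ be the variable in the second factor. Then $\mathcal V$ carries multiplication by $\psi(y/x)$ to $c_n'\,\omega_\pi(-1)^eV_{\pm y}$, where $c'_n>0$, $e$ and the sign depend only on $n$.*

Define $f\mapsto\hat f$ recursively by $\widehat{g\otimes\varphi}=\mathcal V(\hat g\otimes\varphi)$. For $n=1$ this is the Mellin transform, with $c_1=1$. It is unitary, preserves degree by (9), and has the stated behavior under scaling by (8).

It also takes $C_c^\infty(X_n)$ into $\mathcal A_n$. Indeed, if some particle in (9) is not free, then $c(j,\Omega)$ is determined. By (3) this bounds the conductor of $\Omega$, leaving finitely many components. If all particles are free, then $\Omega-\lambda$ is a character, and integration against $\varphi\in C_c^\infty(F^\times)$ leaves finitely many possibilities.

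*Proof of (b) and (c).* Assume both in ranks less than $n$. In (c) we may take $\hat f'=P_\alpha$, with $\alpha$ nonempty and of slopes $<s$. Let $b=n-|\alpha|\ge1$. By induction we may take $f''=g\otimes\varphi$, where $\hat g=P_\beta$ has rank $b-1$ and slopes $>s$, and $\varphi$ is supported on $\operatorname{val}y=\ell$ with $\deg\beta+\ell>bs$. Also by induction, the transform of $f'\otimes g$ is $P_\alpha*P_\beta=\kappa(\alpha,\beta)P_\lambda$. We claim that
$$V_y(P_\alpha*P_\beta)=r(\alpha)\,P_\alpha*V_yP_\beta\tag{10}$$
on every component $\Omega$ of rank $n$.

Suppose either side is nonzero on $\Omega$, and let $J=\{j\in\alpha:\lambda_j\ge\theta_j\}$. In either case Lemma 4 shows that $\lambda_j\le\theta_j$ for $j\in\beta$, and that the content of $J'=\alpha\smallsetminus J$ is contained in $\Omega$. Put $\Omega'=\Omega-J'$, of rank $b+|J|$.

Suppose $J\neq\emptyset$. Since $\alpha$ has slopes $<s$,
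$$s|J|>H_\lambda(\alpha)-H_\lambda(J')=\sum_{j\in J}\lambda_j+c(J,\beta-J')\ge\ell|J|+c(J,\Omega'+\beta).$$
Summing $\lambda_j\le\theta_j$ over $j\in\beta$ gives
$$bs<\deg\beta+\ell\le b\ell+c(\beta,\Omega'-J).$$
Eliminating $s-\ell$, we obtain
$$|J|\,c(\beta,\Omega')>b\,c(J,\Omega')+(b+|J|)\,c(J,\beta).$$
This contradicts (3), because $|\beta|=b-1$.

So all particles of $\alpha$ are free, and $\Omega=\alpha+\Omega''$. For $j\in\beta$, the differences $\theta_j-\lambda_j$ are the same as those for the pair $(\beta,\Omega'')$. In $\lambda'$, a particle $j\in\alpha$ has position $\alpha_j-c(j,\Omega'')$, below all particles of its species that do not come from $\alpha$. Now (7), (9) and the identity
$$\kappa(\alpha,\beta)\,\kappa(\alpha+\beta,\Omega''-\beta)=\kappa(\alpha,\Omega'')\,\kappa(\beta,\Omega''-\beta)$$
prove (10).

It follows that $\widehat{f'\otimes f''}=r(\alpha)c_nc_b^{-1}\,\hat f'*\hat f''$. Both products are isometric, so this positive constant is $1$. This proves (c). Together with Lemma 3, it gives (b) for every polygon with at least two slopes. In each degree only the straight polygon remains, and (b) follows for it by taking orthogonal complements. ∎

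Taking $\alpha$ to be one particle of trivial species shows that every $c_n=1$, and then that every $r_\rho=1$. We deduce that, in rank $n$,
$$V_y\ \text{corresponds to multiplication by}\ \psi(y/x_n).\tag{11}$$
Indeed, as $y\to0$ this multiplication tends strongly to the identity, while (9) gives $V_yP_\lambda=P_\lambda$ on the component of $\lambda$. So the prefactor in Proposition 5(ii) is $1$. For $n=1$, Fourier inversion shows that the sign is $+$. For general $n$, take matrix coefficients between vectors $P_\alpha*P_\beta$ with $|\beta|=1$ and with $\alpha$ fixed and of very negative positions. The particles of $\alpha$ are free, so the last step in the proof of (10), together with (c), reduces the sign to the case $n=1$.

*Proof of (a).* The operator $Q_\chi^\circ$ is the composite of the corresponding operator in the first $n-1$ variables, multiplication by $\psi(x_n/y_{n-1})$, and convolution with $\psi\chi^{-1}$ in the last variable. If $|\chi|=|\cdot|^{-1/2}$, this convolution is a Fourier transform and $Q^\circ_\chi$ is unitary. An unramified twist of $\chi$ only rescales the homogeneous parts of $Q_\chi^\circ$. So these parts are bounded, and it suffices to treat such $\chi$.

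By (8), $V_x[\Gamma(\cdot/\chi)a](\tau)=\chi(x)^{-1}(V_xa)(\tau+\chi)$. Let $f\in C_c^\infty(X_n)$ and $f_x=f(\cdot,x)$. By induction and (11), the transform of $(Q_\chi^\circ f)(\cdot,y)$ at $\tau$ is
$$\begin{aligned}\int\psi(y/x)\chi(x/y)\,V_x[\Gamma(\cdot/\chi)\hat f_x](\tau)\,d^\times x
&=\chi(y)^{-1}\int\psi(y/x)\,(V_x\hat f_x)(\tau+\chi)\,d^\times x\\
&=\chi(y)^{-1}(V_y\hat f)(\tau+\chi)\\
&=V_y[\Gamma(\cdot/\chi)\hat f](\tau).\end{aligned}$$
Since $\mathcal V^{-1}=\mathcal V^*$ sends $h$ to $(\tau,y)\mapsto (V_yh)(\tau)$, this proves (a). ∎

## 6. Proof of Theorem 2

### 6.1. The Bethe ideal

Let $\sigma$ be multiplication by $\omega_\pi(\Lambda)$. It is a unitary automorphism of $(\mathcal A,*)$ that adds $L$ to all slopes, and it corresponds to $f\mapsto f(\Lambda^{-1}\cdot)$. Put
$$\mathcal A^+=\mathcal A_{>s},\qquad\mathcal W=\mathcal A_{>s}\cap\mathcal A_{<s+L},\qquad \mathcal I=\operatorname{span}\{b*\sigma a-\xi^{|a|}a*b\},$$
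where $|a|$ is the rank of $a$. Each $\mathcal W_\Omega=\mathcal W\cap\mathbb C[\Omega]$ is finite-dimensional, and $L^2(D)$ is the completion of $\mathcal W_n$.

Fix a homogeneous $g\in\mathcal W_n$. By Lemma 3, $\mathcal A^+=\mathcal W*\sigma\mathcal A^+$. Define $\partial$ on $\mathcal A^+$ by $\partial(b*\sigma a)=\langle b,g\rangle a$ for $b\in\mathcal W$ and $a\in\mathcal A^+$. Then
$$\partial(b*\sigma a)=\partial(b)*a\qquad(a,b\in\mathcal A^+).\tag{12}$$
For $h\in\mathcal A_n^+$, define $S_h(a)=\partial(a*h)$ on $\mathcal A^+_k$.

Say that $\lambda\to\lambda'$ is a *step* if $P_{\lambda'}$ occurs in $\partial(P_\lambda*P_\eta)$ for some $P_\eta$ occurring in $h$. Write $\operatorname{top}_\rho$ for the largest position of species $\rho$, or $-\infty$ if there is none. For such a step,
$$\begin{aligned}\deg\lambda'&=\deg\lambda+\deg\eta-\deg g-kL,\\
\operatorname{top}_\rho\lambda'&\le\max\big(\operatorname{top}_\rho\lambda-c(\rho,\eta),\ \operatorname{top}_\rho\eta+c(\rho,\lambda)\big)-L|\rho|.\end{aligned}\tag{13}$$
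Indeed, by (1) the maximum bounds the degree of $P_\lambda*P_\eta$ in one variable of species $\rho$, and by (7) the map $\partial$ lowers the remaining positions of that species by at least $L|\rho|$.

Positions in $\mathcal A^+$ are bounded below in terms of the content. So (13) shows that, along any path of steps, the species absent from $h$ disappear. After that, all positions fall below a constant and stay there. Hence there is a finite set of states, closed under steps, which all paths from a given state enter in bounded time.

Thus $S_h$ is the direct sum of a locally nilpotent operator and an invertible operator on a finite-dimensional space, its *core*. Let $\operatorname{tr}_kS_h$ be the trace on the core. It equals the sum of the diagonal entries of $S_h$ in the basis of states.

**Lemma 6.** *We have $\mathcal A=\mathcal W\oplus\mathcal I$. If $\operatorname{pr}$ is the projection onto $\mathcal W$, then*
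$$\langle\operatorname{pr}h,g\rangle=\sum_{k\ge0}\xi^k\operatorname{tr}_kS_h\qquad(h\in\mathcal A_n^+).\tag{14}$$

*Proof.* Modulo $\mathcal I$ we have $\sigma a\equiv\xi^{|a|}a$, so every element is congruent to one in $\mathcal A^+$. A basis element of $\mathcal A^+$ outside $\mathcal W$ has the form $b*\sigma a$ with $|a|>0$. It is congruent to $\xi^{|a|}a*b\in\mathcal A^+$, which has smaller degree. Hence $\mathcal A=\mathcal W+\mathcal I$.

Let $\Phi(h)$ be the right side of (14). By (13), each homogeneous part of $h$ contributes to at most one $k$. For $a,b\in\mathcal A^+$, put $A(u)=\partial(u*b)$ and $B(u)=u*a$. By (12), $S_{b*\sigma a}=BA$ in rank $k$, while $S_{a*b}=AB$ in rank $k-|a|$. The map $A$ identifies their cores, and it vanishes if $k<|a|$. So $\Phi(b*\sigma a)=\xi^{|a|}\Phi(a*b)$. Thus $\Phi(h)=\xi^{-mn}\Phi(\sigma^mh)$, for $m$ large, extends $\Phi$ to a functional on $\mathcal A_n$ that kills $\mathcal I$.

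If $h\in\mathcal W_n$, the term $k=0$ is $\langle h,g\rangle$. For $k>0$, (12) gives
$$S_h^Nu=\partial^N(u*h*\sigma h*\dots*\sigma^{N-1}h).$$
For large $N$ the product has all slopes $<s+NL$, so this vanishes. Therefore $\Phi(h)=\langle h,g\rangle$ on $\mathcal W_n$. As $g$ is arbitrary, $\mathcal W\cap\mathcal I=0$, and (14) follows. ∎

**Lemma 7.** *The space $\mathcal I\cap\mathbb C[\Omega]$ is an ideal for the pointwise product. It is generated by the differences between corresponding coefficients in the expansions of $T(\pi,\rho_w)$ at $w=\infty$ and $w=0$, as $\rho$ runs over species. Its zeros are the Bethe representations in $\Omega$.*

*Proof.* Since one-particle states generate $\mathcal A$, the relations with $a(\rho_z)=z^k$ span $\mathcal I$. Put $W=w^{o_\rho}$. By (1), at a point $\pi$ in general position such a relation has the value
$$\frac1{\kappa(\rho,\rho)(1-t_\rho)}\sum_j b(\pi-\rho_{z_j})\operatorname*{Res}_{W=\zeta_j}\Big[w^k\,\omega_{\rho_w}(\Lambda)\,T(\pi,\rho_w)\frac{dW}W\Big],$$
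where $j$ runs over the variables of species $\rho$. The functions $\zeta_j^i\,b(\pi-\rho_{z_j})$ span the same space as the functions $\zeta_j^i\,h(\pi)$ with $h\in\mathbb C[\Omega]$: both span the Laurent polynomials symmetric in the other variables. The sum of all residues in $\mathbb C^\times$ is the difference of the two coefficients. ∎

For a species $\rho$, expand $\Gamma(\pi/\rho_w)=\sum_d\Theta_d(\pi)w^{-d}$ at $w=\infty$. Then $\Theta_d$ is homogeneous of degree $d$. Let $\Theta_d^*$ be the regular function equal to $\overline{\Theta_d}$ at tempered points. By Lemma 7, modulo $\mathcal I$ the function $T(\pi,\rho_w)$ is a Laurent polynomial $\sum T_dw^{-d}$. Its two expansions, together with (2), give
$$T_d\equiv\begin{cases}\Theta_d&\text{if }d<L|\rho|,\\ \xi^{|\rho|}\,\omega_\rho\big((-1)^n\Lambda\big)^{-1}\omega_\pi(-1)^{|\rho|}\,\Theta^*_{L|\rho|-d}&\text{if }d>0.\end{cases}\tag{15}$$

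### 6.2. Long open chains

By a *symbol of species $\rho$* we mean a series $\Theta=\sum_d\Theta_d$ satisfying $\Theta(\pi'+\pi'')=\Theta(\pi')\Theta(\pi'')$, which on each component is $\prod_jz_j^{-c(j,\rho)}$ times an invertible symmetric power series in the variables of species $\rho$. The expansion of $\Gamma(\pi/\rho)$ is an example. Multiplication by a symbol respects $*$.

Fix a symbol $\Theta$, an integer $k\ge0$, and homogeneous elements $g\in\mathcal W_n$ and $f\in\sigma^m\mathcal W_n$. For *boundary data* $a,b,a',b'\in\mathcal A$ with $|a|-|b|=k=|b'|-|a'|$, define
$$\mathcal Z_N=\big\langle\,\Theta\cdot(a*f*\sigma f*\dots*\sigma^{N-1}f*\sigma^Na'),\ \ b*g*\sigma g*\dots*\sigma^{N-1}g*\sigma^Nb'\,\big\rangle.\tag{16}$$
A *realization* of $\mathcal Z$ consists of an invertible operator $S$ on a finite-dimensional space, vectors $\mathbf u(a,b)$ spanning that space, and covectors $\mathbf v(a',b')$ spanning its dual, such that for each choice of data
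$$\mathcal Z_N=\mathbf v(a',b')\,S^N\,\mathbf u(a,b)\qquad\text{for all large }N.$$

All realizations have the same trace. Indeed, the right side satisfies a reversible linear recurrence, so $\mathcal Z$ determines it for all $N\in\mathbb Z$. Its values at $N=0$ determine the linear relations among the $\mathbf u(a,b)$, and its values at $N=1$ then determine $S$. This is the usual uniqueness of minimal linear realizations. We now construct two realizations.

**Proposition 8.** *Suppose that all states in $h=\Theta f$ have slopes $>s$, and that $d=\deg g+kL-\deg f$ is less than $L|\rho|$. Then $\mathcal Z$ has a realization with trace $\xi^{-k}\langle\operatorname{pr}(\Theta_df),g\rangle$.*

*Proof.* Call a formal sum of states of $\mathcal A_k^+$ *admissible* if it involves finitely many contents and the positions of species other than $\rho$ are bounded. The operator $S_h$ acts on admissible sums, since $\mathcal A^+$ has finitely many states of given content and bounded degree. As after (13), there is a set $\Sigma$ of states, closed under steps, which all paths from a given admissible sum enter in bounded time. It has finitely many contents, and in it only positions of species $\rho$ can be unbounded. Below, $O(1)$ depends only on $\Sigma$, $h$ and $g$.

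*Step 1: all but finitely many states of $\Sigma$ escape.* For $\lambda\in\Sigma$, put $R(\lambda)=\max(\operatorname{top}_\rho\lambda,0)$ and $e(\lambda)=\deg\lambda-R(\lambda)$. Then
$$-O(1)\le e\le kR+O(1).$$
Every $\eta$ occurring in $h$ satisfies $\deg\eta\ge\deg f-c(\rho,\eta)$ and $\deg\eta-\operatorname{top}_\rho\eta\ge-O(1)$. So (13) gives, for each step,
$$e(\lambda')-e(\lambda)\ge\min\big(L|\rho|-d,\ R(\lambda)-O(1)\big).$$
Thus $e$ increases by at least $1$ whenever $R$ exceeds a certain constant. Once $e$ is large enough, $R$ exceeds that constant, so $e$ increases forever.

Now start with $R$ very large. The degree $e+R$ drops by at most $O(1)$ per step. Hence $R$ remains above the constant for the bounded number of steps that $e$ needs to become large. So $e$ increases at every step of every path from such a state.

Let $\Sigma'$ consist of these initial states and all states reachable from them. Then $\Sigma\smallsetminus\Sigma'$ is finite, and a path of length $N$ from $\Sigma'$ ends in degree at least $N-O(1)$. The sums supported on $\Sigma$, modulo those supported on $\Sigma'$, form a finite-dimensional space $E$ on which $S_h$ acts. Let $S$ be the restriction of $S_h$ to the core of $E$.

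*Step 2: $S$ computes $\mathcal Z$.* Given boundary data, choose $j$ so large that $b$ has slopes $<s+jL$, while $\sigma^j\Theta a'$ and $\sigma^jb'$ have slopes $>s$. Using Lemma 3, split $\Theta a*h*\dots*\sigma^{j-1}h$ at slope $s+jL$, and pair its left factor with $b*g*\dots*\sigma^{j-1}g$. What remains is $\sigma^ju$ for an admissible sum $u$. Splitting successively at $s+(j+1)L,\ s+(j+2)L,\dots$ gives $\mathcal Z_N=\mathbf v(S_h^{N-2j}u)$, where
$$\mathbf v(u')=\langle u'*h*\dots*\sigma^{j-1}h*\sigma^j\Theta a',\ g*\dots*\sigma^{j-1}g*\sigma^jb'\rangle .$$
This functional is supported on finitely many states. By Step 1, paths that meet $\Sigma'$ in a fixed number of steps contribute nothing for large $N$. More precisely, increase $j$ so that $\mathbf v$ is replaced by $\mathbf vS_h^i$ with $i$ large. It then vanishes on $\Sigma'$ and descends to $E$. Projecting to the core and absorbing a fixed power of $S$ gives the required formula for $\mathcal Z_N$.

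*Step 3: the vectors and covectors span.* Let $\lambda\in\Sigma\smallsetminus\Sigma'$. The data $(a',b')=(1,P_\lambda)$ give a nonzero multiple of the coordinate functional of $\lambda$ on $E$. For the left data, take $b=1$ and let $a$ be a truncation of $\Theta^{-1}P_\lambda$ in high degree. Then $\Theta a-P_\lambda$ has high degree, and it involves only states whose positions of species other than $\rho$ are those of $\lambda$. Taking $\Sigma$ to allow all positions of species $\rho$, this difference is supported on $\Sigma'$. So these data give the projection of $P_\lambda$ to the core.

*Step 4: the trace.* By (13), diagonal entries of $S_h$ involve only the homogeneous part $\Theta_df$ of $h$. No state outside $\Sigma\smallsetminus\Sigma'$ admits a step to itself. Hence $\operatorname{tr}S=\operatorname{tr}_kS_{\Theta_df}$, and (14) completes the proof. ∎

For test functions $f,g$ and $k\in\mathbb Z$, put
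$$M_k(f,g)=\iint f(x_1,\dots,x_n)\,K(x,y)\,\overline{g(y_{1-k},\dots,y_{n-k})}\,d^\times x\,d^\times y.$$

**Proposition 9.** *Let $\Theta=\Gamma(\cdot/\chi)$, and let the elements in (16) be the transforms of homogeneous $f\in C_c^\infty(\Lambda^mD)$ and $g\in C_c^\infty(D)$. Then $\mathcal Z$ has a realization with trace $M_k(f,g)$.*

*Proof.* Define $\mathcal Z_N^\otimes$ by replacing $*$ with $\otimes$ and $\Theta$ with $Q^\circ_\chi$ in (16). First take boundary data in $C_c^\infty$. Then $\mathcal Z_N^\otimes$ is an integral over variables $x_i,y_i$, numbered so that $\sigma^jf$ and $\sigma^jg$ involve the *letter*
$$\Lambda^{-j}(x_{jn+1},\dots,x_{jn+n};\ y_{jn+1-k},\dots,y_{jn+n-k})\in\operatorname{supp}f\times\operatorname{supp}g .$$
Fix $\ell$ with $\ell n>k$. Each factor of the kernel joins letters at most $\ell$ apart, and these factors are invariant under $j\mapsto j+1$. Everything is locally constant, so we may regard letters as elements of a finite set of cosets.

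Let $\mathbb S$ be the transfer matrix on words of $\ell$ consecutive letters. The weight for appending a letter is the product of its volume, its value of $f\bar g$, and the kernel factors joining it to itself and to earlier letters. Then $\mathcal Z^\otimes_N=\mathbf v\,\mathbb S^{N-N_0}\mathbf u$, with $N_0$ independent of the data. Diagonal entries of $\mathbb S$ come from constant words, that is, from sequences with $x_{i+n}=\Lambda x_i$ and $y_{i+n}=\Lambda y_i$. Therefore $\operatorname{tr}\mathbb S=M_k(f,g)$.

Take $a,b$ of ranks $\ell n+k$ and $\ell n$, supported near points whose last $\ell n$ coordinates spell a prescribed word. Since the kernel never vanishes, $\mathbf u$ is then a nonzero multiple of a fixed power of $\mathbb S$ applied to that word. So the projections of the vectors $\mathbf u$ span the core of $\mathbb S$. The same argument applies at the right end, and we obtain a realization of $\mathcal Z^\otimes$.

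The homogeneous parts of $Q_\chi^\circ$ are bounded. By continuity and finite dimensionality, this realization extends to $L^2$ data involving finitely many degrees.

Finally, absorb a fixed large number of blocks into the data at each end. For data in $\mathcal A$, the remaining factors in (16) then have increasing slopes, by Lemma 3. So Theorem 1 turns $\mathcal Z$ into $\mathcal Z^\otimes$ with $L^2$ data. For data in $C_c^\infty$, the same absorption turns $\mathcal Z^\otimes$ into $\mathcal Z$ with data in $\mathcal A$. Thus the core of $\mathbb S$ computes $\mathcal Z$, and the spanning conditions still hold. ∎

### 6.3. Completion of the proof

*Proof of Theorem 2(a).* Let $\Theta=\Gamma(\cdot/\rho)$. We claim that
$$\langle\operatorname{pr}(\Theta_df),g\rangle=\langle f,\operatorname{pr}(\Theta_d^*g)\rangle\qquad(f,g\in\mathcal W_n,\ d<L|\rho|).\tag{17}$$
Take $f,g$ homogeneous. Since $\operatorname{pr}$ preserves degree modulo $L$, we may assume that $d=\deg g+kL-\deg\sigma^mf$, with $m$ large and $k\ge0$. By Proposition 8, the amplitude for $(\Theta,\sigma^mf,g)$ has trace $\xi^{mn-k}$ times the left side of (17).

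Conjugate (16), move $\Theta$ to the other side, and apply reflection and $\sigma^{N-1}$. The result is the amplitude for $\big((\Theta^*)^\vee,g^\vee,(\sigma^mf)^\vee\big)$, with the same $k$ and $d$. Here $(\Theta^*)^\vee$ is a symbol for the species of $\rho^\vee$, and reflection carries $\mathcal I$ to the ideal defined with $\xi^{-1}$. Apply Proposition 8 with $(\sigma^m\mathcal W)^\vee$ in place of $\mathcal W$. The projection onto $\sigma^m\mathcal W_n$ along $\mathcal I$ is $\xi^{-mn}\sigma^m\operatorname{pr}$. So the conjugate trace is $\xi^{k-mn}\langle\operatorname{pr}(\Theta_d^*g),f\rangle$, which proves (17).

The algebra $\mathcal B=\mathbb C[\Omega]/(\mathcal I\cap\mathbb C[\Omega])$ acts on $\mathcal W_\Omega$ by its regular representation. Let $\mathcal N$ be the unital subalgebra generated by the $\Theta_d$ and $\Theta_d^*$, for all $\rho$ and all $d<L|\rho|$. By (17) it acts by commuting normal operators, and by (15) it contains every $T_d$. We show that $\mathcal N=\mathcal B$.

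Fix $\rho$, and put $c=c(\Omega,\rho)$, $W=w^{o_\rho}$ and $t=t_\rho$. Let $E(W)=\prod(1-\zeta_j/W)=\sum E_iW^{-i}$, the product being over variables of species $\rho$. The coefficient $U=\Theta_{-c}\in\mathcal N$ is a monomial. Since $\mathcal B$ is finite-dimensional, $\mathcal N$ contains the inverses of those of its elements that are units in $\mathcal B$. By (1) and (6),
$$\Big(\sum_dT_dw^{-d}\Big)E(W)=Uw^cE(W/t)+\text{const}\cdot U^{-1}w^{-c-L|\rho|}E(tW).$$
Compare coefficients of $w^cW^{-i}$. Since $T_{-c}=U$, this expresses $U(1-t^i)E_i$ as an $\mathcal N$-linear combination of $E_0,\dots,E_{i-1}$. By induction every $E_i$ lies in $\mathcal N$, so $\mathcal N=\mathcal B$.

Thus $\mathcal B$ is reduced. Evaluations at its points, which are the Bethe representations by Lemma 7, form an orthogonal basis of the dual of $\mathcal W_\Omega$. These evaluations are the $\Psi_\pi$. Their number is $\dim\mathcal W_\Omega$, and summing over $\Omega$ proves (a). ∎

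*Proof of Theorem 2(b).* Choose $\chi$ as the species in its inertial class. Let $f,g\in C_c^\infty(D)$ be homogeneous, and let $\Psi\in\mathcal H$ equal $\bar g$ on $D$. Then
$$\int f\cdot Q_\chi\Psi=\sum_{k\in\mathbb Z}\xi^kM_k(f,g).$$
We claim that, with $d=\deg g+kL-\deg f$,
$$\xi^kM_k(f,g)=\langle\operatorname{pr}(T_d\hat f),\hat g\rangle.\tag{18}$$

Relabeling the variables gives $M_k(f,g)=M_{k+mn}(\sigma^mf,g)$. For $d<L$, take $m$ large and compare the traces in Propositions 8 and 9. With the first case of (15), this proves (18).

For $d\ge L$, conjugate the integral and substitute $x_i'=y_{i-k}$ and $y'_i=-x_{i-k+1}$. This gives
$$\overline{M_k(f,g)}=\chi\big((-1)^n\Lambda\big)\,M_{1-k}\big(g,f(-\,\cdot)\big).$$
On the right, $d$ has become $L-d<L$. The case already proved, (17), and the second case of (15) give (18).

Only finitely many $T_d$ are nonzero on each component. So the sum over $k$ is finite, and
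$$\int f\cdot Q_\chi\Psi=\big\langle\operatorname{pr}\big(T(\cdot,\chi)\hat f\big),\hat g\big\rangle.$$
In other words, the transpose of $Q_\chi$ acts on $\mathcal W_\Omega\simeq\mathcal B$ as multiplication by $T(\cdot,\chi)$. By (a), it remains only to show that $T(\pi,\chi)\to0$ as $\pi$ runs over Bethe representations.

Let $\pi\in\Omega$ and $c=c(\Omega,\chi)$. By (17), the monomial $\prod z_j^{-c(j,\chi)}$ acts unitarily, so it has modulus one at $\pi$. Also $|\kappa(\Omega,\chi)|=|\kappa(\chi,\Omega)|\le q^{-c/2}$, since central $\varepsilon$-factors of unitary pairs have modulus one. Hence, for $|w|=1$,
$$|T(\pi,\chi_w)|\ll_{n,q}\ q^{-c/2}\prod_j\big(1+|w-z_j|^{-1}\big),$$
the product being over variables of species $\chi$.

The function $T(\pi,\chi_w)$ is a trigonometric polynomial of degree at most $L+c$. By Bernstein's inequality, its modulus is at least half its maximum on an arc of length $1/(L+c)$. That arc contains a point at distance $\gg_n1/(L+c)$ from every $z_j$. Therefore
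$$|T(\pi,\chi)|\ll_{n,q}(L+c)^nq^{-c/2}.$$
Only finitely many components have bounded $c$, and each contains finitely many Bethe representations. So $Q_\chi$ is compact, with the stated eigenvalues. ∎

## Appendix. Rankin–Selberg integrals and the proof of Proposition 5

### A.1. Two ingredients

Let $G_n=\mathrm{GL}_n(F)$, with upper unipotent subgroup $N_n$ and mirabolic subgroup $P_n$. Write $\nu=|\det|$ and
$$\mathcal K_n=L^2(N_n\backslash P_n,\psi)=L^2(N_{n-1}\backslash G_{n-1},\psi).$$
Restriction to $P_n$ identifies the completed Whittaker model of any tempered representation with $\mathcal K_n$. For $\phi\in C_c^\infty(N_n\backslash G_n,\psi)$, define $\phi^\pi$ in the Whittaker model of $\pi^\vee$ by requiring $(\phi^\pi,W)_{\mathcal K_n}=\int\phi\overline W$ for all $W$ in that model.

The first ingredient is the Whittaker–Plancherel theorem [BP, §2.14]. With suitable Haar measures, $\phi\mapsto(\phi^\pi)_\pi$ is a unitary isomorphism
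$$L^2(N_n\backslash G_n,\psi)\simeq L^2(\mu_n)\otimes\mathcal K_n,\tag{19}$$
and $\phi=\int\phi^\pi\,d\mu_n(\pi)$. The functions $\phi^\pi$ vanish outside finitely many components and satisfy the tempered growth bound uniformly in $\pi$. We have $(\nu^u\phi)^\pi=\nu^u\phi^{\pi\nu^u}$ for imaginary $u$, and we use this to define $\phi^{\pi\nu^u}$ for all $u$.

The second ingredient is the pair of local functional equations [JPSS, Theorem 2.7]. Below, $\doteq$ means equality up to a positive constant and powers of the two central characters at $-1$, where the constant and the exponents depend only on $n$. Let $W,W'$ be Whittaker functions for tempered $\pi_1,\pi_2$, with $|\pi_1|=n$, and write $\gamma=\gamma(\frac12,\pi_1\times\pi_2^\vee,\psi)$. If $|\pi_2|=n-1$, then
$$\int W\begin{pmatrix}0&1\\h&0\end{pmatrix}\overline{W'(h)}\,dh\doteq\gamma\int W\begin{pmatrix}h&0\\0&1\end{pmatrix}\overline{W'(h)}\,dh.\tag{20}$$
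If $|\pi_2|=n$ and $\Phi\in C_c^\infty(F^n)$, then
$$\int W\overline{W'}(g)\,\hat\Phi(g^{-1}e_1)\,\nu(g)^{-1/2}dg\doteq\gamma\int W\overline{W'}(g)\,\Phi(e_ng)\,\nu(g)^{1/2}dg.\tag{21}$$
Here $g^{-1}e_1$ is a first column, $e_ng$ is a last row, and $\hat\Phi$ is the Fourier transform. All four integrals converge absolutely.

For tempered $\pi$, the expansion in (8) converges on tempered representations twisted by $\nu^{1/2}$. So $V_y$ may be computed on that shifted contour, where $\Gamma(\tau\nu^{1/2}/\pi)=\gamma(\frac12,\tau^\vee\times\pi,\psi)$.

### A.2. Proof of Proposition 5(i)

For $n=1$ this is Mellin inversion. For $n\ge2$, the elements
$$g=x\begin{pmatrix}0&1\\h&0\end{pmatrix}\begin{pmatrix}1_{n-1}&u\\0&1\end{pmatrix},\qquad x\in F^\times,\quad h\in N_{n-1}\backslash G_{n-1},\quad u\in F^{n-1},$$
parametrize an open subset of full measure in $N_n\backslash G_n$, with measure $\nu(h)\,d^\times x\,dh\,du$. Take $\phi(g)=\phi_1(x)\,\nu(h)^{-1/2}\phi_2(h)\,\phi_3(u)$ with test functions $\phi_i$, and pair it with a Whittaker function of $\pi^\vee$.

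The integral over $u$ multiplies the Kirillov function by a Fourier transform of $\phi_3$, evaluated at the last row of $h$. Applying (19) for $G_{n-1}$ and then (20) gives
$$\phi^\pi\begin{pmatrix}h&0\\0&1\end{pmatrix}\doteq\hat\phi_3(-e_{n-1}h)\,\nu(h)^{1/2}\Big(\int\phi_1\omega_\pi\Big)\int\Gamma(\tau\nu^{1/2}/\pi)\,\phi_2^{\tau\nu^{1/2}}(h)\,d\mu_{n-1}(\tau),$$
with any sign depending on $\tau$ placed inside the integral.

Write $h=ph_\eta$, where $p\in P_{n-1}$ and $h_\eta$ has last row $\eta$. Then $\nu(h)\,dh=d_rp\,d\eta$. The formula shows that, after a Fourier transform in $u$, the unitary map (19) is a direct integral over $\eta$. Its fiber at $\eta$ is right translation of $\phi_2$ by $h_\eta$, followed by $\mathcal V_0\otimes1_{\mathcal K_{n-1}}$, where
$$\mathcal V_0(a\otimes\phi_1)(\pi)\doteq\Big(\int\phi_1\omega_\pi\Big)(V_1a)(\pi).$$
Almost every fiber of a unitary direct integral is unitary, so $\mathcal V_0$ is unitary. The formula for $\mathcal V_0$ extends to all $a\in\mathcal A_{n-1}$, because $V_1$ is bounded between components. Composing with multiplication by $\omega_\tau(x)^{-1}$ and by the signs, all of which are unitary, gives $\mathcal V$. ∎

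### A.3. Proof of Proposition 5(ii)

In the coordinates above, $(g^{-1})_{n1}=x^{-1}$. So under (19), multiplication by $\psi(y(g^{-1})_{n1})$ becomes $\mathcal V\,\psi(\pm y/x)\,\mathcal V^{-1}\otimes1$.

Fix test functions $\phi,\phi'$. Let $\Phi$ be the characteristic function of a small neighborhood of $ye_n$, divided by its volume. Then $\hat\Phi(g^{-1}e_1)=\psi(y(g^{-1})_{n1})$ on the support of $\phi$. Apply (21) to $W=(\nu^{1/2}\phi)^\tau$ and $W'=\phi'^{\,\pi}$, and integrate over $\tau$ and $\pi$, as the uniform bounds permit. Since these functions are right invariant under a fixed open subgroup, the integral against $\Phi$ reduces to an integral over $yP_n$. We obtain
$$\int\phi\overline{\phi'}(g)\,\psi\big(y(g^{-1})_{n1}\big)\,dg\doteq\iint\Gamma(\tau\nu^{1/2}/\pi)\frac{\omega_\pi(y)}{\omega_{\tau\nu^{1/2}}(y)}\big(\phi^{\tau\nu^{1/2}},\phi'^{\,\pi}\big)_{\mathcal K_n}d\mu_n(\tau)\,d\mu_n(\pi).$$
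Up to the signs, the right side is the matrix coefficient of $V_y\otimes1$. A factor $\omega_\pi(-1)\omega_\tau(-1)$ replaces $y$ by $-y$. Since $V_y$ is bounded between components and test functions are dense, (ii) follows. ∎
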